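\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\scal}[2]{\langle{#1},{#2}\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{Sharp upper bounds for all eigenvalues of the magnetic Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colbois, El Soufi, Ilias and Savo bounded the eigenvalues of a magnetic Schr\"odinger operator $H_{A,q}$ on a compact manifold $M$ using the mean value of $q$ and a term which is quadratic in the magnetic field. We show that the best possible magnetic term is the least magnetic energy $\E(A)$ of a map from $M$ to the unit sphere of $\ell^2$, and that it grows only linearly with the field. Our main result is that, on a surface of genus zero,
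$$
\abs M\,\lambda_k(H_{A,q})\le \int_M q\,v_g+\E(A)+8\pi(k-1),
$$
and that this is optimal for every metric, every $A$ and every $k$. In higher genus we find the optimal bound up to $O(\log k)$, uniformly in $A$. In all dimensions we obtain bounds of Weyl order in which $\int_Mq\,v_g+\E(A)$ has coefficient one, with no sign condition on the potential. The main tool is a matrix version of Hersch's balancing argument.
\end{abstract}

\section{Introduction}

Throughout, $(M,g)$ is a compact connected Riemannian manifold of dimension $n\ge2$, possibly with smooth boundary, $A$ is a smooth real $1$-form and $q$ is a continuous real function. We write $\nabla^Au=du-iuA$ and $B=dA$, and we consider
$$
H_{A,q}=\Delta_A+q,\qquad \Delta_A=(\nabla^A)^\star\nabla^A,
$$
acting on complex functions, with magnetic Neumann conditions on $\partial M$. Its eigenvalues are $\lambda_1(H_{A,q})\le\lambda_2(H_{A,q})\le\cdots$.

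Colbois, El Soufi, Ilias and Savo \cite{CEIS} proved that $\lambda_1(H_{A,q})$ is at most a quantity $\Gamma(M,A,q)$, recalled in \eqref{Gamma}, and gave bounds for $\lambda_k(H_{A,q})$ in terms of $\Gamma$ and of the geometry. Their estimates amount to upper bounds for
$$
\nu_k(A)=\sup_{q}\Big(\abs M\,\lambda_k(H_{A,q})-\int_Mq\,v_g\Big),
$$
where $\abs M$ is the volume. The aim of this paper is to compute $\nu_k(A)$. We do so for $k=1$ on every manifold, and for all $k$ on surfaces of genus zero.

Without magnetic field much is known. On the $2$-sphere, Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} proved $\abs M\lambda_k(\Delta)\le8\pi(k-1)$, the case $k=2$ being due to Hersch \cite{He}. Grigor'yan, Nadirashvili and Sire \cite{GNS} showed how to reduce potentials of variable sign to potentials of one sign. With a magnetic field, the first eigenvalue of a surface has been bounded by $\norm B_{L^1}$ in \cite{Er} and by $\norm B_{L^\infty}$ in \cite{CLPS}. For closed $A$, its supremum in a conformal class is studied in \cite{CPS}.

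The sharp scalar results do not pass to $H_{A,q}$ by comparison. The inequality $\lambda_k(H_{A,q})\le\lambda_k(\Delta+\abs A^2+q)$, used in the arXiv version of \cite{CEIS}, fails in general. On $\R^2/(2\pi\mathbb Z\times\pi\mathbb Z)$ with $A=\frac12dx_1$, $q=0$ and $k=3$, its two sides are $9/4$ and $5/4$. Orthogonality to a complex function imposes two real conditions, so real test functions only give $\lambda_{2k-1}$ on the right. On the sphere this leads to $16\pi(k-1)$. To reach $8\pi(k-1)$ we construct complex test maps whose derivative does not interact with the magnetic potential.

\subsection{Preliminary facts and notation}

The quadratic form of $H_{A,q}$ is
$$
Q_{A,q}(u)=\int_M\big(\abs{\nabla^Au}^2+q\abs u^2\big)v_g,\qquad u\in H^1(M,\C),
$$
and $Q_{A,q}(u,u')$ is the associated Hermitian form. If $F=(F_j)$ takes values in $\C^r$ or in the complex space $\ell^2$, then $\nabla^A$ acts on each component and $Q_{A,q}(F)=\sum_jQ_{A,q}(F_j)$. For a matrix, $\abs{\cdot}$ is the Hilbert--Schmidt norm and $\norm{\cdot}$ is the operator norm. For a form, $\norm\cdot$ is the $L^2$ norm. The Laplacian $\Delta$ is non-negative.

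Up to a gauge transformation, $A=\delta\psi+h$, with $\delta\psi$ co-exact, $h$ harmonic, and both tangential. Let $\mathcal L_{\mathbb Z}$ be the lattice of tangential harmonic $1$-forms with periods in $2\pi\mathbb Z$. Let $\lambda''_{1,1}$ be the first eigenvalue of the Hodge Laplacian on co-exact $1$-forms, with absolute boundary conditions. The bound of \cite[Theorem 2]{CEIS} is
\begin{equation}\label{Gamma}
\lambda_1(H_{A,q})\le\Gamma(M,A,q):=\frac1{\abs M}\Big(d(h,\mathcal L_{\mathbb Z})^2+\frac{\norm B^2}{\lambda''_{1,1}}+\int_Mq\,v_g\Big),
\end{equation}
the distance being taken in $L^2$. We shall use instead
\begin{gather*}
\E(A)=\inf\Big\{\int_M\abs{\nabla^AU}^2v_g:\ U\in H^1(M,\ell^2),\ \abs U=1\text{ a.e.}\Big\},\\
\Gamma^*(M,A,q)=\frac1{\abs M}\Big(\E(A)+\int_Mq\,v_g\Big).
\end{gather*}
The number $\E(A)$ is gauge invariant, and it is conformally invariant when $n=2$.

\begin{prop}\label{easy}
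One has $\lambda_1(H_{A,q})\le\Gamma^*(M,A,q)\le\Gamma(M,A,q)$.
\end{prop}

\begin{proof}
For the first inequality, sum $\lambda_1\int_M\abs{U_j}^2v_g\le Q_{A,q}(U_j)$ over $j$. For the second, take the test function of \cite{CEIS}, namely the single component $U=e^{i\phi}$ with $d\phi=\omega\in\mathcal L_{\mathbb Z}$. Its energy is $\norm{\omega-h}^2+\norm{\delta\psi}^2$, and $\norm{\delta\psi}^2\le\norm B^2/\lambda_{1,1}''$.
\end{proof}

In particular, every upper bound below remains true with $\Gamma$ in place of $\Gamma^*$.

\subsection{Statement of results}

Let $\pm i\beta_j$, with $\beta_j>0$, be the nonzero eigenvalues of $B$ seen as a skew-symmetric endomorphism, and set ${\rm Tr}^+B=\sum_j\beta_j$. In dimensions $2$ and $3$ this is $\abs B$.

\begin{thm}\label{first}
On any $(M,g)$ and for any $A$:
\begin{enumerate}
\item $\nu_1(A)=\E(A)$.
\item $\displaystyle\lim_{\tau\to+\infty}\frac{\E(\tau A)}\tau=\int_M{\rm Tr}^+B\;v_g$.
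\end{enumerate}
\end{thm}

Thus $\Gamma^*$ is the optimal form of \eqref{Gamma}. If $B\ne0$, it grows like $\tau$ along the ray $\tau A$, whereas $\Gamma$ grows like $\tau^2$.

The same quantity controls the second eigenvalue. Let $V_c(M)$ be the conformal volume of Li and Yau \cite{LY}. The following sharpens \cite[Theorem 5]{CEIS}; for $A=0$ it is due to El Soufi and Ilias \cite{EI}.

\begin{thm}\label{second}
On any $(M,g)$ and for all $A$ and $q$,
$$
\lambda_2(H_{A,q})\le\Gamma^*(M,A,q)+n\Big(\frac{V_c(M)}{\abs M}\Big)^{2/n}.
$$
\end{thm}

We come to the main result.

\begin{thm}\label{main}
Let $M$ be an orientable surface of genus zero, with or without boundary. For every metric $g$, all $A$ and $q$, and every $k\ge1$,
\begin{equation}\label{mainineq}
\lambda_k(H_{A,q})\le\Gamma^*(M,A,q)+\frac{8\pi(k-1)}{\abs M}.
\end{equation}
The inequality is optimal for each $g$, $A$ and $k$. More precisely,
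\begin{equation}\label{exact}
\nu_k(A)=\sup_{g'\in[g]}\abs M_{g'}\,\lambda_k(\Delta_A,g')=\E(A)+8\pi(k-1).
\end{equation}
\end{thm}

In \cite{CEIS} the constant $8\pi$ appears for $k=2$ only, with $\Gamma$ in place of $\Gamma^*$, and for $k\ge3$ the constant is not specified. For $A=0$ and $q=0$ on the sphere, \eqref{mainineq} is the theorem of \cite{KNPP}. Its proof there rests on the existence of maximizing metrics and on the theory of harmonic maps between spheres. We use neither that theorem nor these tools.

In higher genus, $8\pi$ is still the correct coefficient of $k$.

\begin{thm}\label{genus}
Let $M$ be an orientable surface of genus $\gamma$, with or without boundary. There is a constant $c([g])$, depending only on the conformal class, such that for all $A$ and all $k\ge1$,
$$
8\pi(k-1)\le\nu_k(A)-\E(A)\le\min\Big\{8\pi(k-1)\Big\lfloor\frac{\gamma+3}2\Big\rfloor,\ 8\pi(k-1)+c([g])\log k\Big\}.
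$$
\end{thm}

The last statement holds in every dimension.

\begin{thm}\label{general}
Let $(M',g_0)$ be a complete $n$-manifold with ${\rm Ric}\ge-(n-1)a^2$, $a\ge0$. Let $M\subset M'$ be a compact smooth domain, possibly all of $M'$, and let $g$ be conformal to $g_0$ on $M$. For all $A$, $q$ and $k\ge 1$,
$$
\lambda_k(H_{A,q})\le\Gamma^*(M,A,q)+c_n\Big(\frac{a^n\abs M_{g_0}+k}{\abs M_g}\Big)^{2/n},
$$
where $c_n$ depends only on $n$. In particular, if $g=g_0$,
$$
\lambda_k(H_{A,q})\le\Gamma^*(M,A,q)+c_na^2+c_n\Big(\frac k{\abs M}\Big)^{2/n}.
$$
\end{thm}

This contains both parts of \cite[Theorem 6]{CEIS} and allows a boundary. In the Ricci bound of that theorem, $\Gamma$ carries an unspecified factor $c_1$ and one assumes $\abs A^2+q\ge0$. Here the factor is one and there is no such assumption.

We do not determine $\nu_k(A)$ exactly for $k\ge2$ in positive genus or in dimension $n\ge3$. Nor do we know whether the logarithm in Theorem \ref{genus} can be removed uniformly in $A$.

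The proof of \eqref{mainineq} is in Sections \ref{balancing} and \ref{upper}, and can be read independently of the rest.

\section{The optimal bound for the first eigenvalue of $H_{A,q}$}

The first part of Theorem \ref{first} is a duality between potentials and densities, of the kind familiar from density functional theory \cite{Li}. We derive it from a lemma which will also serve for the higher eigenvalues.

\subsection{A penalized problem}

The lemma produces a potential $w\ge0$ which lifts the whole spectrum above a given level. That a minimizer with linearly dependent components satisfies a positivity condition is a known principle in semidefinite programming \cite{BM}. Ginzburg--Landau problems with many components are used in eigenvalue optimization in \cite{KS}.

\begin{lemma}\label{lift}
Let $\lambda<\lambda_k(H_{A,q})$ and $Q=Q_{A,q-\lambda}$. Let $0<\eps<1$, and let $K>0$ satisfy $K\ge\lambda-q$ on $M$. There exist a continuous function $w$ with $0\le w\le K$ and a map $F\in C^1(M,\C^k)$ with $F_k=0$ such that:
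\begin{enumerate}
\item[(i)] $\abs F\le1$ on $M$, and $\abs F^2\ge1-\eps$ wherever $w>0$;
\item[(ii)] $Q(F_j,u)+\int_MwF_j\bar u\,v_g=0$ for all $j$ and all $u\in H^1(M,\C)$;
\item[(iii)] $Q(u)+\int_Mw\abs u^2v_g\ge0$ for all $u\in H^1(M,\C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth convex function $P$ with $P=0$ on $(-\infty,1-\eps]$ and $P'=K$ on $[1,\infty)$. On $H^1(M,\C^k)$ set
$$
J(F)=Q(F)+\int_MP(\abs F^2)v_g.
$$
The retraction $F\mapsto F/\max(1,\abs F)$ is $1$-Lipschitz on $\C^k$ and commutes with multiplication by phases, so it does not increase $\abs{\nabla^AF}$. By the choice of $K$, it does not increase $(q-\lambda)\abs F^2+P(\abs F^2)$ either. Hence a minimizer $F$ of $J$ on $\{\abs F\le1\}$, which exists by the direct method, minimizes $J$ on the whole space.

Put $w=P'(\abs F^2)$. Then (i) holds and (ii) is the Euler--Lagrange equation. By elliptic regularity $F\in W^{2,p}$ for all finite $p$, so $F$ is $C^1$ and $w$ is continuous.

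By (ii), $Q(u)=-\int_Mw\abs u^2v_g\le0$ on the span of $F_1,\dots,F_k$. Since $\lambda<\lambda_k(H_{A,q})$, this span has dimension less than $k$. As $J$ is invariant under $U(k)$, we may assume $F_k=0$. Replacing $F_k$ by $su$ then changes $J$ by $s^2\big(Q(u)+\int_Mw\abs u^2v_g\big)+o(s^2)$, which gives (iii).
\end{proof}

We record two consequences in terms of the measure $\mu=w\abs F^2v_g$. For a real Lipschitz function $\chi$, take $u=\chi^2F_j$ in (ii) and sum the real parts over $j$. This gives
\begin{equation}\label{ims}
Q(\chi F)=\int_M\abs{d\chi}^2\abs F^2v_g-\int_M\chi^2d\mu\le\int_M\abs{d\chi}^2v_g-\int_M\chi^2d\mu.
\end{equation}
Next, (iii) says that $\lambda\le\lambda_1(H_{A,q+w})$. By Proposition \ref{easy} and (i),
\begin{equation}\label{transfer}
\lambda\le\Gamma^*(M,A,q)+\frac{\mu(M)}{(1-\eps)\abs M}.
\end{equation}
To estimate $\lambda_k(H_{A,q})$ it is therefore enough to bound $\mu(M)$ independently of $\lambda$ and $\eps$.

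\subsection{Proof of Theorem \ref{first}}

1. Proposition \ref{easy} gives $\nu_1(A)\le\E(A)$. For the converse we construct continuous functions $V_L$ such that, along a sequence $L\to\infty$,
\begin{equation}\label{VL}
V_L\ge0,\qquad\lambda_1(H_{A,-V_L})\ge0,\qquad\int_MV_L\,v_g\to\E(A).
\end{equation}
Apply Lemma \ref{lift} with $q=0$, $\lambda=K=L>1$, $\eps=L^{-2}$, and $k$ so large that $\lambda_k(\Delta_A)>L$. Call the resulting map $F^L$ and put $V_L=L-w$. The first two properties in \eqref{VL} hold, and Proposition \ref{easy} gives $\int_MV_Lv_g\le\E(A)$. By (ii) and (i),
\begin{equation}\label{GL}
\int_M\abs{\nabla^AF^L}^2v_g+L\int_M(1-\abs{F^L}^2)v_g=L\abs M-\mu(M)\le\int_MV_L\,v_g+\frac{\abs M}L.
\end{equation}

Expand $F^L=\sum_je_jc_j^L$, where $(e_j)$ is an orthonormal eigenbasis of $\Delta_A$ and $c_j^L\in\C^k\subset\ell^2$. After a unitary transformation of the target (Gram--Schmidt), $c_j^L$ lies in the span of the first $j$ coordinate vectors. The sums $\sum_j(1+\lambda_j(\Delta_A))\abs{c^L_j}^2$ are bounded by \eqref{GL}. Hence a subsequence of $F^L$ converges, strongly in $L^2(M,\ell^2)$ and weakly in $H^1$, to a map $U$. By \eqref{GL}, $\abs U=1$ almost everywhere and
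$$
\E(A)\le\int_M\abs{\nabla^AU}^2v_g\le\liminf\int_MV_L\,v_g.
$$
This proves \eqref{VL}, and so $\nu_1(A)\ge\E(A)$.

\medskip
2. We use the usual Gaussian states of semiclassical analysis (see \cite{HM}), all at once. Extend $g$ and $A$ to a closed $n$-manifold $M'\supset M$. Fix $\eps>0$ and let $S=(B^TB+\eps^2)^{1/2}$, a smooth field of positive definite endomorphisms. For $y\in M'$ and $p=\exp_y\xi$ close to $y$, let $\theta_y(p)$ be the integral of $A$ along the geodesic from $y$ to $p$. Then $A-d\theta_y=\frac12B_y(\xi,\cdot)+O(\abs\xi^2)$. With a fixed cut-off $\eta$, equal to $1$ near $0$ and supported below the injectivity radius, set
$$
u_y(p)=\eta(\abs\xi)\exp\Big(i\tau\theta_y(p)-\frac\tau4\scal{S_y\xi}\xi\Big).
$$
Up to an exponentially small error,
$$
\abs{\nabla^{\tau A}u_y}^2=\frac{\tau^2}4\Big(\abs{S_y\xi}^2+\abs{B_y\xi}^2+O(\abs\xi^3)\Big)\abs{u_y}^2.
$$
We fix $p$ and integrate in $y$ by Laplace's method. The Gaussian has covariance $(\tau S_p)^{-1}$, and $\abs{B\xi}\le\abs{S\xi}$. Hence, uniformly in $p$,
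$$
\int_{M'}\abs{\nabla^{\tau A}u_y(p)}^2dy\le\Big(\frac\tau2\tr S_p+o(\tau)\Big)\int_{M'}\abs{u_y(p)}^2dy.
$$
Regard $u$ as a map from $M$ to $L^2(M')\cong\ell^2$, and let $U=u/\abs u$. Since $\abs{\nabla^{\tau A}U}\le\abs{\nabla^{\tau A}u}/\abs u$, we get $\limsup\E(\tau A)/\tau\le\frac12\int_M\tr S\,v_g$. As $\eps\to0$, the right side tends to $\int_M{\rm Tr}^+B\,v_g$.

For the lower bound, let $\omega$ be a smooth $2$-form supported in the interior of $M$, with operator norm at most $1$ at each point. Write $D=\nabla^{\tau A}$ and let $\abs U=1$. Then $\abs{\sum_{a,b}\omega^{ab}\scal{D_aU}{D_bU}}\le\abs{DU}^2$. Integrating by parts and using $[D_a,D_b]=-i\tau B_{ab}$, we obtain
$$
\tau\int_M\scal\omega B\,v_g\le\norm{DU}^2+\norm{\delta\omega}\,\norm{DU}.
$$
Since $\E(\tau A)=O(\tau)$, it follows that $\liminf\E(\tau A)/\tau\ge\int_M\scal\omega Bv_g$. Take for $\omega$ the form $BS^{-1}$ multiplied by cut-off functions increasing to $1$, and let $\eps\to0$. The right side tends to $\int_M{\rm Tr}^+B\,v_g$. \qed

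\section{An upper bound for the second eigenvalue of $H_{A,q}$}

We prove Theorem \ref{second}. Apply Lemma \ref{lift} with $k=2$, so that $F=(f,0)$. By \eqref{transfer} it suffices to show
\begin{equation}\label{mu2}
\mu(M)\le nV_c(M)^{2/n}\abs M^{1-2/n}.
\end{equation}
We may assume $\mu(M)>0$. Then $Q(f)=-\mu(M)<0$.

Let $x:M\to\Sph^N$ be a conformal immersion. By Hersch's lemma \cite{He,LY}, after composing with a M\"obius transformation we have $\int_Mx_a\,d\mu=0$ for each coordinate $x_a$. By (ii), this means $Q(f,x_af)=0$. The form $Q$ is not negative definite on any two-dimensional space, so $Q(x_af)\ge0$. Summing \eqref{ims} over $a$ and applying H\"older's inequality, we find
$$
\mu(M)\le\int_M\abs{dx}^2v_g\le n\,{\rm Vol}(x)^{2/n}\abs M^{1-2/n},
$$
where ${\rm Vol}(x)$ is the volume of the metric induced by $x$. By definition, $V_c(M)$ is the infimum over $x$ of the supremum of this volume on the M\"obius orbit of $x$. This gives \eqref{mu2}. \qed

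\section{Upper bounds for the higher eigenvalues of $H_{A,q}$}

In Sections \ref{balancing}--\ref{higher genus}, $M$ is an orientable surface of genus $\gamma$. By gluing discs along $\partial M$ and extending the metric, we view $M$ as a domain in a closed Riemann surface $\Sigma$ of the same genus.

\subsection{A matrix version of Hersch's argument}\label{balancing}

Hersch's test maps are parametrized by the unit ball of $\R^3$. Ours are parametrized by a ball of matrices. They are a form of the characteristic function of a row contraction, a classical object in operator theory (see \cite{Po}).

Fix integers $m,r\ge1$ and a number $0<t<1$. Let $\mathcal B$ be the compact convex set of linear maps $T:\C^{3m+r}\to\C^m$ with $\norm T\le1$. Write $T=(Z_1,Z_2,Z_3,b)$, where the $Z_a$ are $m\times m$ matrices and $b$ is $m\times r$. Then
\begin{equation}\label{contraction}
\sum_{a=1}^3Z_aZ_a^*+bb^*\le I_m.
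\end{equation}
For $y\in\R^3$ put $Z(y)=\sum_ay_aZ_a$, so that $\norm{Z(y)}\le\abs y$. For $y\in\Sph^2$ define
$$
G(y)=(I_m-tZ(y))^{-1}b,\qquad
X(y)=\begin{pmatrix}ty_1G(y)\\ty_2G(y)\\ty_3G(y)\\I_r\end{pmatrix},\qquad
\Theta(y)=(I-T^*T)^{1/2}X(y).
$$
These matrices are smooth in $y$ and jointly continuous in $(T,y)$. The next three lemmas give their pointwise properties, their energy, and the choice of $T$.

\begin{lemma}\label{horizontal}
Let $\widehat\Theta=\begin{pmatrix}\Theta\\ \sqrt{1-t^2}\,G\end{pmatrix}$. For every vector $e$ tangent to $\Sph^2$,
$$
\widehat\Theta^*\widehat\Theta=I_r,\qquad\widehat\Theta^*\,\partial_e\widehat\Theta=0,\qquad(\partial_e\widehat\Theta)^*\,\partial_e\widehat\Theta=t^2\abs e^2\,G^*G.
$$
\end{lemma}

\begin{proof}
We have $TX(y)=tZ(y)G(y)+b=G(y)$. Therefore
\begin{align*}
\widehat\Theta(y)^*\widehat\Theta(y')&=X(y)^*X(y')-G(y)^*G(y')+(1-t^2)G(y)^*G(y')\\
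&=I_r-t^2\big(1-\scal y{y'}\big)G(y)^*G(y').
\end{align*}
The factor $1-\scal y{y'}=\frac12\abs{y-y'}^2$ vanishes to second order on the diagonal. The three formulas are the value, the derivative in $y'$, and the mixed second derivative at $y'=y$.
\end{proof}

\begin{lemma}\label{energy}
For every $T\in\mathcal B$ one has $\int_{\Sph^2}\abs{G(y)}^2dy\le4\pi m$.
\end{lemma}

\begin{proof}
Let $(y,e_1,e_2)$ be an orthonormal basis of $\R^3$. Put $R=(I_m-tZ(y))^{-1}$ and $Y_j=tRZ(e_j)$, and note that $tRZ(y)=R-I_m$. By \eqref{contraction},
$$
bb^*\le I_m-t^2Z(y)Z(y)^*-t^2\sum_{j=1}^2Z(e_j)Z(e_j)^*.
$$
Since $\abs G^2=\tr(Rbb^*R^*)$, this gives
\begin{equation}\label{pointwise}
\abs G^2\le\abs R^2-\abs{R-I_m}^2-\sum_j\abs{Y_j}^2=2\re\tr R-m-\sum_j\abs{Y_j}^2.
\end{equation}
The function $\Phi(y)=\log\abs{\det(I_m-tZ(y))}$ is smooth on $\Sph^2$. Its second derivative at $s=0$ along the geodesic $y\cos s+e_j\sin s$ is $\re\big(\tr(R-I_m)-\tr Y_j^2\big)$. Summing over $j=1,2$, we get
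$$
-\Delta\Phi=2\re\tr R-2m-\sum_j\re\tr Y_j^2.
$$
Every square matrix satisfies $\re\tr Y^2\le\abs Y^2$. So \eqref{pointwise} yields $\abs G^2\le m-\Delta\Phi$, and we integrate over $\Sph^2$.
\end{proof}

\begin{lemma}\label{fixed}
Let $\mathcal M$ be a continuous map from $\mathcal B$ to the complex $(3m+r)\times m$ matrices. There is $T\in\mathcal B$ with $(I-T^*T)^{1/2}\mathcal M(T)=0$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the nearest point projection onto $\mathcal B$ for the Hilbert--Schmidt norm. By Brouwer's theorem, $T\mapsto\Pi(T+\mathcal M(T)^*)$ has a fixed point $T$. It satisfies
$$
\re\tr\big(T'\mathcal M(T)\big)\le\re\tr\big(T\mathcal M(T)\big)\quad\text{for all }T'\in\mathcal B.
$$
Take a singular value decomposition $\mathcal M(T)=\sum_j\sigma_ja_jc_j^*$, with $\sigma_j>0$ and with orthonormal families $(a_j)$ and $(c_j)$. The choice $T'=\sum_jc_ja_j^*$ gives $\sum_j\sigma_j\le\sum_j\sigma_j\re(c_j^*Ta_j)$. Since $\norm T\le1$, this forces $\abs{Ta_j}=1$ for all $j$. Hence $(I-T^*T)^{1/2}a_j=0$ for all $j$.
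\end{proof}

We combine the lemmas into the basic estimate. Vectors of $\C^r$ are columns.

\begin{prop}\label{key}
Let $x:\Sigma\to\Sph^2$ be holomorphic and non-constant. Let $F\in H^1(M,\C^r)$ and $\kappa>0$ be such that
\begin{equation}\label{fibre}
\sum_{p\in M,\ x(p)=y}F(p)F(p)^*\le\kappa I_r\quad\text{for almost every }y\in\Sph^2.
\end{equation}
Then, for all $A$, $q$ and $k\ge1$,
$$
\lambda_k(H_{A,q})\int_M\abs F^2v_g\le Q_{A,q}(F)+8\pi\kappa(k-1).
$$
\end{prop}

\begin{proof}
The case $k=1$ is clear, so let $m=k-1\ge1$. Put $\lambda=\lambda_k(H_{A,q})$ and $Q=Q_{A,q-\lambda}$, and let $\phi_1,\dots,\phi_m$ be the first $m$ eigenfunctions. Fix $0<t<1$, and write $G$, $X$, $\Theta$, $\widehat\Theta$ also for their compositions with $x$. We apply Lemma \ref{fixed} to
$$
\mathcal M(T)=\int_MXF\,(\bar\phi_1,\dots,\bar\phi_m)\,v_g.
$$
For the resulting $T$, every component of $\Theta F$ is orthogonal to $\phi_1,\dots,\phi_m$. Hence $Q(\Theta F)\ge0$.

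By Lemma \ref{horizontal}, $\abs{\widehat\Theta F}=\abs F$, and the two terms of
$$
\nabla^A(\widehat\Theta F)=\widehat\Theta\,\nabla^AF+(d\widehat\Theta)F
$$
are orthogonal at every point, whatever $A$ is. With $F_t=\sqrt{1-t^2}\,GF$, this gives
\begin{equation}\label{split}
Q(\Theta F)+Q(F_t)=Q(\widehat\Theta F)=Q(F)+t^2\int_M\abs{GF}^2\abs{dx}^2v_g.
\end{equation}
Since $x$ is conformal, $\abs{dx}^2$ is twice its Jacobian. By \eqref{fibre} and Lemma \ref{energy},
\begin{equation}\label{cost}
\int_M\abs{GF}^2\abs{dx}^2v_g=2\int_{\Sph^2}\sum_{x(p)=y}\abs{G(y)F(p)}^2dy\le2\kappa\int_{\Sph^2}\abs G^2dy\le8\pi\kappa m.
\end{equation}
It follows that
$$
Q(F)+8\pi\kappa m\ge Q(F_t)\ge-\max_M\abs{q-\lambda}\int_M\abs{F_t}^2v_g.
$$
Now let $t\to1$. We have $\abs{F_t}^2\le\abs F^2\le\kappa$, and $\int_M\abs{F_t}^2\abs{dx}^2v_g\le8\pi\kappa m(1-t^2)$ by \eqref{cost}. As $dx$ has finitely many zeros, $\int_M\abs{F_t}^2v_g\to0$. Thus $Q(F)+8\pi\kappa m\ge0$.
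\end{proof}

\subsection{Proof of Theorem \ref{main}: the inequality}\label{upper}

Let $x:\Sigma\to\Sph^2$ be holomorphic of degree $d\ge1$, and let $U\in H^1(M,\ell^2)$ satisfy $\abs U=1$. The map $F=(U_1,\dots,U_r)$ satisfies \eqref{fibre} with $\kappa=d$. Apply Proposition \ref{key}, let $r\to\infty$, and take the infimum over $U$. We obtain
\begin{equation}\label{degree}
\abs M\lambda_k(H_{A,q})\le\E(A)+\int_Mq\,v_g+8\pi d(k-1).
\end{equation}
In genus zero we can take $d=1$, which is \eqref{mainineq}. Since $\E(A)$ is conformally invariant, both suprema in \eqref{exact} are at most $\E(A)+8\pi(k-1)$.

\subsection{Proof of Theorem \ref{main}: optimality}\label{sharp}

We show that both suprema in \eqref{exact} are at least $\E(A)+8\pi(k-1)$, in any genus. As in the work of Colbois and El Soufi \cite{CE} on the Laplacian, we attach $k-1$ small spheres.

We use a standard fact (compare \cite{RT}). If finitely many coordinate discs with radii tending to $0$ are removed from the interior of a compact surface, then the lower limit of the $j$-th Neumann eigenvalue of $H_{A,q}$ on the complement is at least $\lambda_j(H_{A,q})$. Indeed, harmonic extension to the discs is bounded in $H^1$ uniformly in the radii. So orthonormal eigenfunctions with bounded eigenvalues subconverge, weakly in $H^1$ and strongly in $L^2$, to an orthonormal family on the surface, and the energy is lower semicontinuous.

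Fix $0<\theta<1$. By \eqref{VL} there is a continuous $V_0\ge0$ with $\Delta_A-V_0\ge0$ and $\int_MV_0v_g\ge\theta\E(A)$. Choose $k-1$ interior points, with a conformal coordinate $z$ centred at each. On each disc $D_j=\{\abs z<\rho\eps\}$, define $W$ by
$$
\tfrac12Wg=\frac{4\eps^2\abs{dz}^2}{(\eps^2+\abs z^2)^2}.
$$
With this metric, $D_j$ is a cap of the unit sphere which depends only on $\rho$. Fix $\rho$ so large that the cap has area greater than $4\pi\theta$ and second Neumann eigenvalue greater than $2\theta$. In the metric of the cap, $\abs A=O(\eps)$. So, for small $\eps$,
\begin{equation}\label{inside}
\int_{D_j}\abs{\nabla^Au}^2v_g\ge\theta\int_{D_j}W\abs u^2v_g
\end{equation}
for all $u$ satisfying one complex linear condition.

On $M_\eps=M\setminus\bigcup_jD_j$ we have, for small $\eps$ and all $u$,
\begin{equation}\label{outside}
\int_{M_\eps}\abs{\nabla^Au}^2v_g\ge\theta\int_{M_\eps}V_0\abs u^2v_g.
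\end{equation}
This is trivial if $V_0=0$. Otherwise $\Delta_A$ has no kernel, because a function in its kernel has constant modulus. Then $\Delta_A-\theta V_0\ge(1-\theta)\Delta_A>0$, and \eqref{outside} follows from the fact above.

Choose a continuous $V\ge0$ with $V\le\theta V_0$ on $M_\eps$ and $V\le\theta W$ on the discs. For small $\eps$ we can arrange that
$$
\int_MV\,v_g\ge\theta^3\big(\E(A)+8\pi(k-1)\big).
$$
By \eqref{inside} and \eqref{outside}, $Q_{A,-V}\ge0$ on a subspace of codimension at most $k-1$. Hence $\lambda_k(H_{A,-V})\ge0$ and $\nu_k(A)\ge\int_MVv_g$. Letting $\theta\to1$ gives the claim for $\nu_k(A)$.

For the supremum over metrics we may assume $V\not\equiv0$. Then $\lambda_k(H_{A,-\theta V})>0$. Indeed, if $u\ne0$ and $Q_{A,-\theta V}(u)\le0$, then $\int_MV\abs u^2v_g>0$, since otherwise $\nabla^Au=0$ and $\abs u$ would be a positive constant. Thus $Q_{A,-V}(u)<0$, which cannot hold on a whole $k$-dimensional space. Now take a smooth $V'>0$, uniformly close to $\theta V$, with $\lambda_k(H_{A,-V'})>0$. The metric $g'=V'g$ has $\lambda_k(\Delta_A,g')\ge1$ and area $\int_MV'v_g$. Letting $V'\to\theta V$ and $\theta\to1$ completes the proof. \qed

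\medskip
For $k=1$, this argument and Proposition \ref{easy} show that the conformal invariant $\sup_{g'\in[g]}\abs M_{g'}\lambda_1(\Delta_A,g')$ of \cite{CPS} equals $\E(A)$ in every genus.

\subsection{Proof of Theorem \ref{genus}}\label{higher genus}

The lower bound was proved in Section \ref{sharp}. The first upper bound is \eqref{degree}, because $\Sigma$ carries a meromorphic function of degree at most $\lfloor(\gamma+3)/2\rfloor$, as in the Yang--Yau inequality \cite{YY}. For the second upper bound we may assume $k\ge2$. The idea is to separate the sheets of the covering, so that \eqref{fibre} holds with $\kappa=1$.

\medskip
\emph{A family of coverings.} Embed $\Sigma$ in a projective space as a curve other than a line, transverse to the hyperplane at infinity. Let $f_1,f_2$ be generic linear functions of the affine coordinates. They have simple poles at the points at infinity, $df_1$ and $df_2$ have no common zero, and $\varphi=-df_1/df_2$ is not constant.

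Fix a closed disc $D\subset\C$ of regular values of $\varphi$ which avoids the values of $\varphi$ at the points at infinity. For $s\in D$, the function $x_s=f_1+sf_2$ has simple poles at these points, and $dx_s=(s-\varphi)df_2$. So its ramification points are exactly the points of $\varphi^{-1}(s)$, and they are simple. We fix a conformal metric on $\Sigma$. The positive constants $c,C$ below depend only on these choices.

\medskip
\emph{Separating the sheets.} Take $\lambda$, $Q$, $F$ and $\mu$ as in Lemma \ref{lift}. The disc $D$ contains $k$ disjoint discs of radius $c/k$. For the centre $s$ of one of them, the set $\Omega=\{\abs{\varphi-s}<c/k\}$ satisfies $\mu(\Omega\cap M)\le\mu(M)/k$.

Let $\varrho$ be the distance to $\varphi^{-1}(s)$. After decreasing $c$, we have $\varrho\ge c/k$ outside $\Omega$. Moreover $x_s$ is injective on the ball of centre $p$ and radius $c\varrho(p)$, for every $p$. This follows from the local model $z\mapsto z^2$ and the compactness of $D$. A Whitney covering by such balls provides real Lipschitz functions $\chi_1,\dots,\chi_l$ on $\Sigma$ with the following properties:
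\begin{itemize}
\item $x_s$ is injective on the support of each $\chi_j$;
\item $\sum_j\chi_j^2\le1$, with equality outside $\Omega$;
\item $\sum_j\abs{d\chi_j}^2\le C\varrho^{-2}$, and all the $\chi_j$ vanish where $\varrho<c/(2k)$.
\end{itemize}
In particular $\sum_j\int_M\abs{d\chi_j}^2v_g\le C\log k$.

\medskip
\emph{Conclusion.} Let $\widetilde F=(\chi_1F,\dots,\chi_lF)$. Its values at distinct points of a fibre of $x_s$ are orthogonal and have norm at most $1$. So $\widetilde F$ satisfies \eqref{fibre} with $\kappa=1$. Since $\lambda<\lambda_k(H_{A,q})$, Proposition \ref{key} and \eqref{ims} give
$$
-8\pi(k-1)\le Q(\widetilde F)\le C\log k-\Big(1-\frac1k\Big)\mu(M).
$$
Thus $\mu(M)\le8\pi k+2C\log k\le8\pi(k-1)+c([g])\log k$. We insert this in \eqref{transfer} and let $\lambda\to\lambda_k(H_{A,q})$ and $\eps\to0$. \qed

\subsection{Proof of Theorem \ref{general}}

We use the following decomposition theorem of Hassannezhad \cite[Theorem 2.1]{Ha}.

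\smallskip
\emph{Let $\mathcal X$ be a complete, locally compact metric space in which every ball of radius $\rho\le1$ is covered by $N$ balls of radius $\rho/2$. Let $\mu$ be a finite non-atomic Borel measure on $\mathcal X$. For every $l\ge1$ there are measurable sets $E_j\subset E_j'$, $j=1,\dots,l$, with the $E_j'$ disjoint and $\mu(E_j)\ge\mu(\mathcal X)/(c(N)l)$, such that one of the following holds.}

\emph{(a) Each $E_j$ is an annulus with radii $r_j<R_j\le1$, and $E'_j$ is the concentric annulus with radii $r_j/2$ and $2R_j$.}

\emph{(b) Each $E'_j$ is the $r_0$-neighbourhood of $E_j$, where $r_0>0$ is an absolute constant.}

\smallskip
By rescaling $g_0$ we may assume $a=1$. The case $a=0$ then follows by letting $a\to0$. Take $\lambda$, $Q$, $F$ and $\mu$ as in Lemma \ref{lift} for the metric $g$, and regard $\mu$ as a measure on $M'$. By the Bishop--Gromov inequality, the theorem applies to $(M',g_0)$ with $N=N(n)$. Below, $C$ denotes constants depending only on $n$.

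Take $l=3k$. Fewer than $k$ of the sets $E_j'\cap M$ have $g$-volume greater than $\abs M_g/k$, and the same holds for $g_0$. We keep $k$ indices for which neither happens. For each of them, let $\chi_j$ be the usual piecewise linear function of the distance, equal to $1$ on $E_j$ and to $0$ outside $E_j'$. Then $\int_M\abs{d\chi_j}_{g_0}^nv_{g_0}$ is at most $C$ in case (a), by Bishop's inequality, and at most $C\abs M_{g_0}/k$ in case (b). This integral is conformally invariant, so H\"older's inequality gives
$$
\int_M\abs{d\chi_j}_g^2v_g\le C\Big(1+\frac{\abs M_{g_0}}k\Big)^{2/n}\Big(\frac{\abs M_g}k\Big)^{1-2/n}.
$$

Suppose that $Q(\chi_jF)<0$ for all $k$ indices. Each $\chi_jF$ then has a component on which $Q$ is negative. These components vanish outside disjoint sets, so they span a $k$-dimensional space on which $Q$ is negative definite. This contradicts $\lambda<\lambda_k(H_{A,q})$.

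Hence $Q(\chi_jF)\ge0$ for some $j$, and \eqref{ims} gives $\mu(E_j)\le\int_M\abs{d\chi_j}_g^2v_g$. Therefore
$$
\frac{\mu(M)}{\abs M_g}\le C\Big(\frac{\abs M_{g_0}+k}{\abs M_g}\Big)^{2/n},
$$
and the theorem follows from \eqref{transfer}. \qed

\begin{thebibliography}{99}

\bibitem{BM} S.~Burer and R.~D.~C. Monteiro.
A nonlinear programming algorithm for solving semidefinite programs via low-rank factorization.
{\em Math. Program.}, 95:329--357, 2003.

\bibitem{CE} B.~Colbois and A.~El~Soufi.
Extremal eigenvalues of the Laplacian in a conformal class of metrics: the ``conformal spectrum''.
{\em Ann. Global Anal. Geom.}, 24:337--349, 2003.

\bibitem{CEIS} B.~Colbois, A.~El~Soufi, S.~Ilias, and A.~Savo.
Eigenvalues upper bounds for the magnetic Schr\"odinger operator.
arXiv:1709.09482, 2017; {\em Comm. Anal. Geom.}, 30, 2022. Theorem numbers refer to the arXiv version.

\bibitem{CLPS} B.~Colbois, C.~L\'ena, L.~Provenzano, and A.~Savo.
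Geometric bounds for the magnetic Neumann eigenvalues in the plane.
{\em J. Math. Pures Appl.}, 179:454--497, 2023.

\bibitem{CPS} B.~Colbois, L.~Provenzano, and A.~Savo.
Magnetic ground states and the conformal class of a surface.
arXiv:2503.16940, 2025.

\bibitem{EI} A.~El~Soufi and S.~Ilias.
Majoration de la seconde valeur propre d'un op\'erateur de Schr\"odinger sur une vari\'et\'e compacte et applications.
{\em J. Funct. Anal.}, 103:294--316, 1992.

\bibitem{Er} L.~Erd\H{o}s.
Spectral shift and multiplicity of the first eigenvalue of the magnetic Schr\"odinger operator in two dimensions.
{\em Ann. Inst. Fourier}, 52:1833--1874, 2002.

\bibitem{GNS} A.~Grigor'yan, N.~Nadirashvili, and Y.~Sire.
A lower bound for the number of negative eigenvalues of Schr\"odinger operators.
{\em J. Differential Geom.}, 102:395--408, 2016.

\bibitem{Ha} A.~Hassannezhad.
Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem.
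{\em J. Funct. Anal.}, 261:3419--3436, 2011.

\bibitem{HM} B.~Helffer and A.~Mohamed.
Semiclassical analysis for the ground state energy of a Schr\"odinger operator with magnetic wells.
{\em J. Funct. Anal.}, 138:40--81, 1996.

\bibitem{He} J.~Hersch.
Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes.
{\em C. R. Acad. Sci. Paris S\'er. A}, 270:1645--1648, 1970.

\bibitem{KNPP} M.~Karpukhin, N.~Nadirashvili, A.~V. Penskoi, and I.~Polterovich.
An isoperimetric inequality for Laplace eigenvalues on the sphere.
{\em J. Differential Geom.}, 118:313--333, 2021.

\bibitem{KS} M.~Karpukhin and D.~Stern.
Existence of harmonic maps and eigenvalue optimization in higher dimensions.
{\em Invent. Math.}, 236:713--778, 2024.

\bibitem{LY} P.~Li and S.-T. Yau.
A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces.
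{\em Invent. Math.}, 69:269--291, 1982.

\bibitem{Li} E.~H. Lieb.
Density functionals for Coulomb systems.
{\em Int. J. Quantum Chem.}, 24:243--277, 1983.

\bibitem{Po} G.~Popescu.
Characteristic functions for infinite sequences of noncommuting operators.
{\em J. Operator Theory}, 22:51--71, 1989.

\bibitem{RT} J.~Rauch and M.~Taylor.
Potential and scattering theory on wildly perturbed domains.
{\em J. Funct. Anal.}, 18:27--59, 1975.

\bibitem{YY} P.~C. Yang and S.-T. Yau.
Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds.
{\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 7:55--63, 1980.

\end{thebibliography}

\end{document}
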